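\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dv}{div}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}

\begin{document}

\title[Zero-cycles over fields of dimension one]
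{On zero-cycles and $R$-equivalence over fields of cohomological dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a smooth projective variety $X$, let $A_0(X)$ be the group of zero-cycles of degree zero modulo rational equivalence. We construct a field $K$ of characteristic $0$ and cohomological dimension $1$ and a smooth quartic threefold $X$ over $K$ such that $A_0(X)$ is infinite and $X(K)$ has infinitely many $R$-equivalence classes. This gives negative answers, for fields of cohomological dimension $1$, to two questions of Colliot-Th\'el\`ene on rationally connected varieties. More generally, for every prime $p$ we obtain smooth Fano hypersurfaces over such fields for which $A_0(X)/p$ has any prescribed infinite dimension. The ratio of their dimension to their degree can be arbitrarily large.
\end{abstract}

\maketitle

Let $X$ be a smooth projective variety over a field $K$. Two points of $X(K)$ are called $R$-equivalent if they are joined by a chain of $K$-morphisms $\PP^1\to X$ linked at $K$-points. The set of classes is denoted by $X(K)/R$. The group $A_0(X)$ is the kernel of the degree map $\CH_0(X)\to\Z$. Points that are $R$-equivalent have the same class in $\CH_0(X)$.

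Colliot-Th\'el\`ene \cite[Questions 10.11 and 11.3]{CT11} asked whether these two invariants are trivial for rationally connected varieties over fields of dimension one, such as function fields of complex curves, $\CC((t))$ and $C_1$-fields. In their most general form the questions read as follows.

\medskip

{\it Let $K$ be a perfect field of cohomological dimension at most $1$ and $X$ a smooth projective separably rationally connected $K$-variety. Does $X(K)/R$ have at most one element?}

\medskip

{\it Under the same assumptions, is $A_0(X)=0$?}

\medskip

Theorem \ref{th:main} and Corollary \ref{cor:quartic} show that both answers are no, and that the two invariants can be infinite already in dimension three. The special case of $C_1$-fields is not decided here.

The earlier results known to us are affirmative. In characteristic $0$ one has $A_0(X)=0$ for geometrically rational surfaces over every field of cohomological dimension at most $1$ \cite{CT83}, and further classes of varieties are listed in \cite{CT11}. The group $A_0(X)$ vanishes for all separably rationally connected varieties over finite fields \cite{KS03}. Both invariants are trivial for rationally simply connected varieties over $\CC((t))$ and over function fields of complex curves \cite{Pi12}. The recent preprints \cite{IHC} and \cite{Wu} treat $A_0(X)$ for arbitrary rationally connected varieties over these two kinds of fields.

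Our fields are built by the scheme that Tikhonov \cite{Ti21} used for the genus of division algebras, a variant of Merkurjev's construction \cite{Me92}. One adjoins function fields of Severi--Brauer varieties transfinitely often, checking that a short list of conditions on an auxiliary object survives each step. We use such a tower twice. The first one keeps a Fano hypersurface without points; examples of this kind are due to Colliot-Th\'el\`ene and Madore (see Remark \ref{rem:CTM}). We then make a hypersurface degenerate to two components that meet along a hypersurface without points. The second tower keeps infinitely many such degenerations at once. Specialization was applied to zero-cycles and $R$-equivalence by Koll\'ar \cite{Ko04}, and reducible degenerations of hypersurfaces were applied to zero-cycles by Totaro \cite{To16}.

All fields below have characteristic $0$, and $p$ is a fixed prime. We write $G_F$ for the absolute Galois group of a field $F$ and $|F|$ for its cardinality. A field is called $p$-special if the degrees of all its finite extensions are powers of $p$. For a coherent sheaf $\cE$ on a geometrically integral projective $F$-variety, $\rk\cE$ is its generic rank and $\chi(\cE)=\sum_i(-1)^i\dim_F H^i(\cE)$.

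Fix a power $q\ge 3$ of $p$ and an algebraically closed field $C$. Let $k_0:=C(a_0,\dots,a_q)$ be a rational function field, and put
$$
f:=a_0x_0^q+\dots+a_qx_q^q,\qquad L:=k_0(\sqrt[q]{a_0},\dots,\sqrt[q]{a_q}).
$$
Let $Z\subset\PP^q_{k_0}$ be the smooth hypersurface $f=0$. The first tower will consist of extensions $F/k_0$ with the following two properties:

\smallskip

(A) $\chi(\cE)\equiv\rk\cE \pmod p$ for every coherent sheaf $\cE$ on $Z_F$;

(B) $F\otimes_{k_0}L$ is a field.

\begin{example}\label{ex:start}
The field $k_0$ satisfies (A) and (B). Only (A) needs a proof. The equation $f=0$ defines a subvariety $\mathcal Z\subset\PP^q_C\times\A^{q+1}_C$. It is a vector bundle over $\PP^q_C$, and $Z$ is the generic fiber of its projection to $\A^{q+1}_C$. Hence the maps $K_0(\PP^q_C)\to K_0(Z)$ and $\Pic(\PP^q_C)\to\Pic(Z)$ are surjective. So $\Pic(Z)$ is generated by the hyperplane class $h$, and $K_0(Z)$ is generated by the sheaves $\cO_Z(i)$ with $i\ge0$. By Lucas' theorem, $\binom nq\equiv\lfloor n/q\rfloor\pmod p$ for all $n\ge 0$. Therefore
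$$
\chi(\cO_Z(i))=\binom{i+q}{q}-\binom{i}{q}\equiv 1\pmod p .
$$
Since $\chi$ and $\rk$ are additive, (A) follows.
\end{example}

The role of the two conditions is explained by the next lemma.

\begin{lemma}\label{l:meaning}
Let $F/k_0$ be a field extension.

(1) If $F$ satisfies {\rm(A)}, then $f$ has no nontrivial zero over $F$.

(2) If $F$ satisfies {\rm(B)}, then the map $\Br(F)\to\Br(F(Z))$ is injective.
\end{lemma}

\begin{proof}
(1) The structure sheaf of a rational point would have rank $0$ and Euler characteristic $1$.

(2) Over $L$ the variety $Z$ becomes isomorphic to the Fermat hypersurface $\Phi$ of degree $q$, which is defined over $C$. Since $H^1(\Phi,\cO_\Phi)=0$, we have $\Pic(\Phi_M)=\Pic(\Phi)$ for every field extension $M/C$. Put $\Lambda:=\Pic(Z_L)$ and $\Gamma:=\Gal(L/k_0)$. By (B), $G_F$ acts on $\Pic(Z_{\overline F})=\Lambda$ through a surjection onto $\Gamma$. The Hochschild--Serre spectral sequence and the injectivity of $\Br(Z_F)\to\Br(F(Z))$ give an exact sequence
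$$
\Pic(Z_F)\longrightarrow\Lambda^\Gamma\longrightarrow\Br(F)\longrightarrow\Br(F(Z)).
$$
It thus suffices to show that $\Lambda^\Gamma=\Z h$. For $F=k_0$, the sequence and Example \ref{ex:start} show that $\Lambda^\Gamma/\Z h$ is a torsion group. But $\Lambda/\Z h$ is torsion-free. Indeed, if $q\ge4$, then $\Lambda=\Z h$ by the Lefschetz theorem. If $q=3$, then $\Lambda$ is the Picard lattice of a cubic surface, and $h$ is primitive because $h^2=3$.
\end{proof}

We first consider a single step of the tower.

\begin{proposition}\label{p:one step}
Let $F/k_0$ satisfy {\rm(A)} and {\rm(B)}. Let $F'$ be either

(1) a finite extension of $F$ of degree prime to $p$, or

(2) the function field of the Severi--Brauer variety $S$ of a central division $F$-algebra $D$ whose degree $m$ is a power of $p$.

Then $F'$ satisfies {\rm(A)} and {\rm(B)}.
\end{proposition}

\begin{proof}
The field $F\otimes_{k_0}L$ has $p$-power degree over $F$, while $F'/F$ is of degree prime to $p$ or regular. So these two extensions of $F$ are linearly disjoint, which is (B) for $F'$.

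In case (1), the direct image along $Z_{F'}\to Z_F$ multiplies both $\chi$ and $\rk$ by $[F':F]$. Hence (A) for $F$ implies (A) for $F'$.

Consider case (2). The variety $S$ carries a vector bundle $\cJ$ of rank $m$ with a right action of $D$. By Quillen's theorem \cite[\S 8, Theorem 4.1]{Qu73}, applied over the base $Z_F$, the group $K_0(Z_F\times S)$ is generated by the classes of the sheaves
$$
\cJ^{\otimes i}\otimes_{D^{\otimes i}}\cM,\qquad 0\le i<m,
$$
where $\cM$ is a vector bundle on $Z_F$ with a left action of $D^{\otimes i}$. The restriction to the generic fiber $K_0(Z_F\times S)\to K_0(Z_{F'})$ is surjective. So it is enough to verify (A) for the restriction $\cG$ of such a sheaf.

The generic fiber of $\cJ^{\otimes i}$ is a simple right module over the split algebra $D^{\otimes i}_{F'}$ of degree $m^i$. Hence $\cM_{F'}\cong\cG^{\oplus m^i}$, and
$$
\chi(\cG)=\chi(\cM)/m^i,\qquad \rk\cG=\rk\cM/m^i .
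$$

Suppose that $D^{\otimes i}$ is split over $F$. Then $\cM\cong\cN^{\oplus m^i}$ for a vector bundle $\cN$ on $Z_F$, and
$$
\chi(\cG)=\chi(\cN)\equiv\rk\cN=\rk\cG\pmod p .
$$

Suppose that $D^{\otimes i}$ is not split over $F$. By Lemma \ref{l:meaning}, it is not split over $F(Z)$ either. So both $\ind(D^{\otimes i})$ and $\ind(D^{\otimes i}_{F(Z)})$ are divisible by $p$. The dimension of a finitely generated module over a central simple algebra is divisible by the product of the degree and the index. We apply this to the cohomology groups of $\cM$, which are $D^{\otimes i}$-modules, and to the generic fiber of $\cM$, which is a $D^{\otimes i}_{F(Z)}$-module. It follows that $pm^i$ divides $\chi(\cM)$ and $\rk\cM$. Thus $\chi(\cG)\equiv0\equiv\rk\cG\pmod p$.
\end{proof}

\begin{remark}\label{rem:CTM}
Fields of cohomological dimension $1$ over which a hypersurface of degree $p$ in $\PP^p$ has no zero-cycle of degree $1$ were constructed in \cite{CTM04} for $p=3$ and in \cite{CT05} for $p\ge5$, also by means of towers of Severi--Brauer varieties. Proposition \ref{p:one step} is a short route to such fields for all prime powers $q\ge3$. It uses Quillen's theorem in the same way as the proof of the index reduction formula in \cite{SV92}. Euler characteristics of coherent sheaves were used to study the index of a variety in \cite{ELW15}.
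\end{remark}

Iterating these steps, we reach a field of dimension one.

\begin{proposition}\label{p:tower}
Every field $F$ has an extension $E(F)$ with $|E(F)|=|F|$ such that

(1) $E(F)$ is $p$-special, its Brauer group is trivial, and its cohomological dimension is at most $1$;

(2) if $F$ is an extension of $k_0$ satisfying {\rm(A)} and {\rm(B)}, then so is $E(F)$;

(3) if $\Omega$ is a $p$-special field with $\Br(\Omega)=0$ and $|\Omega|>|F|$, then every embedding $F\to\Omega$ extends to $E(F)$.
\end{proposition}

\begin{proof}
Choose a well-ordering of the $p$-primary part $U$ of $\Br(F)$. We define fields $F^\alpha$, $\alpha\in U$, by transfinite recursion. Let $F^{<\alpha}$ be the union of $F$ and the fields $F^\beta$ with $\beta<\alpha$. Let $F^\alpha$ be the function field of the Severi--Brauer variety of the division algebra that represents $\alpha$ over $F^{<\alpha}$. Finally, let $F^+$ be the fixed field of a Sylow pro-$p$ subgroup of the absolute Galois group of $\bigcup_\alpha F^\alpha$. The field $F^+$ is $p$-special and splits every class in $U$. Since $|U|\le|F|$, we have $|F^+|=|F|$. Now put
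$$
F_0:=F,\qquad F_{n+1}:=F_n^+,\qquad E(F):=\bigcup_{n\ge0}F_n .
$$

(1) Every finite extension of $E(F)$, and every central simple algebra over it, is defined over some $F_n$ with $n\ge1$. Such a field $F_n$ is $p$-special, so its Brauer group is $p$-primary and is split by $F_{n+1}$. Hence $E(F)$ is $p$-special and $\Br(E(F))=0$. A $p$-special field contains the $p$th roots of unity, so $H^2(G_{E(F)},\Z/p)=0$. For a pro-$p$ group this means that the cohomological dimension is at most $1$ \cite[Chapter I, \S 4.1]{Se97}.

(2) Conditions (A) and (B) pass to directed unions of fields. For (A), this is because every coherent sheaf is defined over a member of the union, and $\chi$ and $\rk$ do not change under field extension. The fixed field of a Sylow pro-$p$ subgroup is a directed union of finite extensions of degree prime to $p$. So the claim follows from Proposition \ref{p:one step} by transfinite induction.

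(3) We extend the embedding step by step, taking unions at limit stages. Let $M$ be a field of the tower that has already been embedded in $\Omega$. There are two kinds of steps.

Let $S$ be a Severi--Brauer variety over $M$. Since $\Br(\Omega)=0$, there is a finitely generated extension $M'$ of $M$ inside $\Omega$ such that $S_{M'}$ is a projective space. As $|M'|<|\Omega|$, the field $\Omega$ has infinite transcendence degree over $M'$. A point whose affine coordinates are algebraically independent over $M'$ gives an $M$-embedding $M(S)\to\Omega$.

Let $P$ be a Sylow pro-$p$ subgroup of $G_M$. An extension $\overline M\to\overline\Omega$ of the embedding induces a homomorphism $G_\Omega\to G_M$. Its image is a pro-$p$ group, so it lies in a conjugate of $P$. After composing $\overline M\to\overline\Omega$ with a suitable element of $G_M$, we may assume that the image lies in $P$. Then the fixed field of $P$ is mapped into $\Omega$.
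\end{proof}

We turn to the degeneration. Let $k$ be a $p$-special field, and let $g\in k[x_0,\dots,x_{N-1}]$, $N\ge3$, be a form of degree $e\ge2$ without nontrivial zeros over $k$. Put $c:=g(1,0,\dots,0)\in k^*$ and
$$
\Omega:=\bigcup_{n\ge1}k((t^{1/n})).
$$
Let $X\subset\PP^N$ be the hypersurface over $k(t)$ given by
\begin{equation}\label{eq:X}
y\,\bigl(g(x_0,\dots,x_{N-1})-cy^e\bigr)+t\,\bigl(x_0^{e+1}+\dots+x_{N-1}^{e+1}+y^{e+1}\bigr)=0 .
\end{equation}
It is the generic member of a pencil containing the Fermat hypersurface. Hence it is smooth and geometrically integral. The same equation defines a projective model over each ring $k[[t^{1/n}]]$. All these models have the same special fiber $X_0=H\cup Y$, where
$$
H=\{y=0\},\qquad Y=\{g=cy^e\}.
$$
Every point $P\in X(\Omega)$ has a reduction $\overline P\in X_0(k)$.

\begin{proposition}\label{p:degeneration}
(1) Let $P_1,\dots,P_r\in X(\Omega)$ and $n_1,\dots,n_r\in\Z$. If $\sum_i n_i[P_i]\in p\CH_0(X_\Omega)$, then
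$$
\sum_{i:\ \overline P_i\in Y}n_i\equiv0\pmod p .
$$

(2) Let $M\subset\Omega$ be a subfield containing $t$ and the coefficients of $g$, with $|M|<|k|$. Then there are points $P,Q\in X(\Omega)$, each generic over $M$, such that $\overline P\notin Y$ and $\overline Q\in Y$.
\end{proposition}

\begin{proof}
(1) The intersection $H\cap Y$ is the hypersurface $g=0$ in $H$, so it has no $k$-points. Since $k$ is $p$-special, all its closed points have degree divisible by $p$. For a closed point $z\in X_0$, define $\delta(z)\in\Z/p$ by
$$
\delta(z):=\deg z\ \text{ if } z\in Y,\qquad \delta(z):=0\ \text{ if } z\notin Y,
$$
and extend $\delta$ to zero-cycles by linearity.

Let $W\subset X_0$ be an integral curve and $\varphi\in k(W)^*$. If $W\subset Y$, then $\delta(\dv\varphi)=\deg(\dv\varphi)=0$. Otherwise $W\subset H$. Then $W\cap Y\subset H\cap Y$, so $\delta$ vanishes on every closed point of $W$. Thus $\delta$ induces a homomorphism $\CH_0(X_0)\to\Z/p$.

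The points $P_i$ and the given relation are defined over $\Omega_n:=k((t^{1/n}))$ for some $n$. The model over $k[[t^{1/n}]]$ gives a specialization homomorphism
$$
\sigma:\CH_0(X_{\Omega_n})\longrightarrow\CH_0(X_0)
$$
with $\sigma([P_i])=[\overline P_i]$; see \cite[\S 20.3]{Fu98}. No regularity of the model is needed for this. Applying $\delta\circ\sigma$ to the relation gives the congruence.

(2) Since $|M|<|k|$, we can choose $u_1,\dots,u_{N-1}\in k$ algebraically independent over $M$. Substitute $(x_0,\dots,x_{N-1})=(1,tu_1,\dots,tu_{N-1})$ in \eqref{eq:X}. The result is a polynomial in $y$ over $k[[t]]$ whose reduction modulo $t$ is $cy(1-y^e)$. By Hensel's lemma, the simple roots $0$ and $1$ lift to roots in $k[[t]]$. This gives points $P,Q\in X(\Omega)$ with
$$
\overline P=(1:0:\dots:0:0)\notin Y,\qquad \overline Q=(1:0:\dots:0:1)\in Y .
$$
The affine coordinates of each of these points generate a field of transcendence degree $N-1=\dim X$ over $M$. So both points are generic over $M$.
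\end{proof}

\begin{theorem}\label{th:main}
Let $p$ be a prime, $q\ge3$ a power of $p$, and let $j\ge1$ and $N$ be integers with $q^j<N\le(q+1)^j$. Let $I$ be an infinite set. There exist a field $K$ of characteristic $0$, a smooth hypersurface $X\subset\PP^N_K$ of degree $q^j+1$, and points $P_i\in X(K)$, $i\in I$, with the following properties:

(1) $K$ is $p$-special, has cohomological dimension $1$, and $|K|=|I|$;

(2) $X$ is a Fano variety, and in particular it is rationally connected;

(3) the classes of the points $P_i$ are linearly independent in $\CH_0(X)/p$.

Consequently, the set $X(K)/R$ has cardinality $|I|$, and the $\Z/p$-vector space $A_0(X)/p$ has dimension $|I|$.
\end{theorem}

\begin{proof}
Take the algebraically closed field $C$ with $|C|>|I|$, and put $k:=E(k_0)$. By Example \ref{ex:start}, Proposition \ref{p:tower} and Lemma \ref{l:meaning}, the field $k$ is $p$-special of cohomological dimension at most $1$, and $f$ has no nontrivial zero over $k$.

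Following Lang \cite{La52}, we define forms $f_s$ by $f_1:=f$ and
$$
f_{s+1}:=f\bigl(f_s(x^{(0)}),\dots,f_s(x^{(q)})\bigr),
$$
where $x^{(0)},\dots,x^{(q)}$ are disjoint sets of variables. The form $f_s$ has degree $q^s$, depends on $(q+1)^s$ variables, and has no nontrivial zero over $k$. Let $g$ be obtained from $f_j$ by setting all but the first $N$ variables equal to $0$, and put $e:=q^j$.

Let $\Omega$ and $X$ be as in Proposition \ref{p:degeneration}. The hypersurface $X$ is defined over the countable subfield
$$
B:=\Q(a_0,\dots,a_q,t)\subset\Omega,
$$
and from now on we regard it as a $B$-variety. Its degree $e+1$ is at most $N$, so it is a Fano variety. Fano varieties in characteristic $0$ are rationally connected \cite{Ca92,KMM92}. This gives (2).

By Puiseux's theorem, every finite extension of $k((t))$ is contained in $k'((t^{1/n}))$ for some $n$ and some finite extension $k'/k$. Hence $\overline\Omega=\Omega\otimes_k\overline k$ and $G_\Omega\cong G_k$. So $\Omega$ is $p$-special of cohomological dimension at most $1$, and $\Br(\Omega)=0$ \cite[Chapter II, \S 3.1]{Se97}. Note also that $|\Omega|\ge|k|>|I|$.

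Let $F$ be the direct limit of the function fields $B(X^J)$, where $J$ runs over the finite subsets of $I$. For $i\in I$, let $P_i\in X(F)$ be the point given by the projection to the $i$th factor. Put $K:=E(F)$. Then $|K|=|F|=|I|$, and $K$ is $p$-special of cohomological dimension at most $1$.

Fix $i\in I$ and choose a well-ordering of $I$. By Proposition \ref{p:degeneration}(2) and transfinite recursion, there are points $Q_l\in X(\Omega)$, $l\in I$, such that
\begin{itemize}
\item $Q_l$ is generic over the field generated over $B$ by the affine coordinates of the points $Q_{l'}$ with $l'<l$;
\item $\overline Q_l\in Y$ if and only if $l=i$.
\end{itemize}
The proposition applies at each stage because these fields have cardinality at most $|I|<|k|$. Every finite subfamily $(Q_l)_{l\in J}$ is a point of $X^J$ that is generic over $B$. We therefore get a $B$-embedding $F\to\Omega$ taking $P_l$ to $Q_l$ for all $l$. By Proposition \ref{p:tower}(3), it extends to a $B$-embedding $\iota_i:K\to\Omega$.

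Now let $\sum_l n_l[P_l]\in p\CH_0(X_K)$, where almost all $n_l$ are zero. Base change along $\iota_i$ gives $\sum_l n_l[Q_l]\in p\CH_0(X_\Omega)$. By Proposition \ref{p:degeneration}(1), $n_i\equiv0\pmod p$. As $i$ was arbitrary, (3) is proved.

In particular, the points $P_i$ are pairwise not $R$-equivalent. For a fixed $i_0\in I$, the classes $[P_i]-[P_{i_0}]$, $i\ne i_0$, are linearly independent in $A_0(X_K)/p$. Since $|K|=|I|$, this gives the last assertion of the theorem. Finally, $A_0$ of a rationally connected variety over an algebraically closed field is zero. So $K$ is not algebraically closed, and its cohomological dimension is exactly $1$.
\end{proof}

\begin{corollary}\label{cor:quartic}
The rational function field $\Q(a_0,a_1,a_2,a_3,t)$ has a countable extension $K$ of cohomological dimension $1$ over which the smooth quartic threefold $X\subset\PP^4$ given by
$$
y\,(a_0x_0^3+a_1x_1^3+a_2x_2^3+a_3x_3^3-a_0y^3)+t\,(x_0^4+x_1^4+x_2^4+x_3^4+y^4)=0
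$$
has infinitely many $R$-equivalence classes and infinite group $A_0(X_K)$.
\end{corollary}

\begin{proof}
Apply the construction of Theorem \ref{th:main} with $p=q=3$, $j=1$, $N=4$ and $I$ countable.
\end{proof}

\begin{corollary}\label{cor:low degree}
For every prime $p$ and every $\lambda>0$, there are a field $K$ of characteristic $0$ and cohomological dimension $1$ and a smooth Fano hypersurface $X\subset\PP^N_K$ of degree $d$, with $N>\lambda d$, such that $X(K)/R$ and $A_0(X)/p$ are infinite.
\end{corollary}

\begin{proof}
Take $N=(q+1)^j$ and $d=q^j+1$ in Theorem \ref{th:main}, with $j$ large enough.
\end{proof}

\begin{remark}
For $A_0(X)$, dimension three is the smallest possible by \cite{CT83}. The fields $K$ of Theorem \ref{th:main} are not $C_1$: they embed in $\Omega$, over which $f$ has no nontrivial zero. However, they are $p$-special, so every form over $K$ of degree prime to $p$ in at least two variables has a nontrivial zero. Taking $p$ large, we see that both questions still have negative answers if one also assumes the $C_1$ condition for all forms of degree below any given bound.
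\end{remark}

\end{document}
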